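# Burr's conjecture for all oriented paths, and an almost linear bound for all oriented trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burr conjectured in 1980 that every digraph of chromatic number at least $2k-2$ contains every oriented tree on $k$ vertices. We prove the conjecture for all oriented paths. For arbitrary oriented trees we show that chromatic number $O(k(\log\log k)^2)$ suffices, improving the bound $O(k\log k)$ of Fan, Lu and Chen. We also prove the conjecture asymptotically for all trees of radius $o(k/\log k)$, and obtain a linear bound for all trees in terms of the fractional chromatic number.

## 1. Introduction

Digraphs are finite and have no loops, parallel arcs or 2-cycles. Excluding 2-cycles loses nothing, since deleting one arc of each preserves the underlying graph. The chromatic number $\chi$ is that of the underlying graph. Copies need not be induced, and $\log$ has base 2.

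For an oriented tree $T$, let $f(T)$ be the least integer such that every digraph of chromatic number at least $f(T)$ contains $T$.

**Conjecture (Burr [5]).** If $T$ has $k\ge2$ vertices, then $f(T)\le 2k-2$.

Regular tournaments show that this would be tight for out-stars.

Our starting point is the paper of Nassar and Yuster [12] on feedback arc sets and their complements, the acyclic subgraphs. It recalls the problem of finding acyclic subgraphs of large chromatic number [1, 7, 11]. Addario-Berry, Havet, Linhares Sales, Reed and Thomassé [1] posed that problem as a route to Burr's conjecture, having proved that an acyclic digraph of chromatic number $k$ contains every oriented tree on $k$ vertices. Fox, Kwan and Sudakov [7] showed that this route cannot give a bound better than $k^{4/3-o(1)}$. We get past this obstruction by using an acyclic set that changes as the tree is built.

### Previous results

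The successive general bounds on $f(T)$ were:

- $(k-1)^2$, by Burr [5];
- $k(k-1)/2+1$, by Addario-Berry et al. [1];
- $O(k^{3/2})$, by Bessy, Gonçalves and Reinald [4];
- $31\log(k!)=O(k\log k)$, by Fan, Lu and Chen [6] in September 2026.

The conjecture holds for antidirected trees [14, 15], and for large $k$ when the host is a tournament [10].

A *block* of an oriented path is a maximal directed subpath. The Gallai–Hasse–Roy–Vitaver theorem gives $f(P)=k$ for directed paths. The same holds for paths with two blocks when $k\ge4$ [2]. For paths with $q\ge2$ blocks, $f(P)\le(q-1)(k-3)+3$ [4]. Arbitrarily oriented paths are singled out as an open case in [7], and to my knowledge no linear bound was known for them.

### New results

**Theorem 1.** Burr's conjecture holds for all oriented paths. More precisely, if $P$ has $k\ge2$ vertices and its first block has $b$ arcs, then
$$f(P)\le 2k-1-b.$$

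The case $b=k-1$ is the Gallai–Hasse–Roy–Vitaver theorem.

**Theorem 2.** If $T$ is an oriented tree with $k\ge2$ vertices and $\ell$ leaves, then

(a) $f(T)\le \ell(k-1)$;

(b) $f(T)=O(k\log^2\ell)$.

**Theorem 3.** Every oriented tree $T$ on $k\ge4$ vertices satisfies
$$f(T)=O\big(k(\log\log k)^2\big).$$

**Theorem 4.** For every $\varepsilon>0$ there is $C_\varepsilon$ such that every oriented tree $T$ with $k\ge2$ vertices and radius $h$ satisfies
$$f(T)\le(2+\varepsilon)k+C_\varepsilon h\log k.$$

Thus Burr's conjecture holds asymptotically when $h=o(k/\log k)$. This covers almost all labelled oriented trees [13].

**Theorem 5.** Let $k\ge2$. Every digraph of fractional chromatic number at least $4k-4$ contains every oriented tree on $k$ vertices. For in- and out-arborescences, $2k-2$ suffices.

We do not prove the full conjecture, or a linear bound on $f(T)$ for all trees.

The main new arguments are in Sections 3 and 4, which are elementary and deterministic. They build on the removal of kernels from acyclic digraphs, used in [1]. Section 5 refines the absorbing-set method of [6]. Section 6 is independent of Sections 3–5.

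## 2. Preliminaries

Put $g(T)=f(T)-1$, the largest chromatic number of a $T$-free digraph. The one-vertex tree has $g=0$. We identify a set of vertices with the subdigraph it induces, and often use $\chi(A\cup B)\le\chi(A)+\chi(B)$.

A *$+$-neighbour* is an out-neighbour and a *$-$-neighbour* is an in-neighbour. For $d\in\{+,-\}$, a set $A$ is *$d$-absorbing* if every vertex outside $A$ has a $d$-neighbour in $A$. A *$d$-kernel* is a stable $d$-absorbing set. We need five standard facts.

**(F1)** *Every digraph has an acyclic $d$-absorbing set.* Scan the vertices in any order, choosing a vertex when it has no $d$-neighbour already chosen.

**(F2)** *Every acyclic digraph has a $d$-kernel.* Do the same in an order in which each vertex comes after all its $d$-neighbours.

**(F3)** *If $A,B$ are disjoint acyclic sets and no vertex of $B$ has a $d$-neighbour in $A$, then $A\cup B$ is acyclic.*

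**(F4)** *A digraph of maximum out-degree at most $x$ has chromatic number at most $2x+1$.* Every subgraph has average degree at most $2x$.

**(F5)** [1] *An acyclic $T$-free digraph has chromatic number at most $|T|-1$.* Let $t$ be a leaf of $T$ that is a $d$-neighbour of its parent. Deleting a $d$-kernel leaves a $(T-t)$-free digraph, and induction applies.

## 3. Oriented paths

Fix a digraph with vertex set $V$ and an oriented path $P=p_0p_1\dots p_m$, where $m\ge1$. Define $d_j$ so that $p_{j-1}$ is a $d_j$-neighbour of $p_j$. A *$j$-path* is a copy of $p_0\dots p_j$. Its *end* is the image of $p_j$.

We will maintain a set that has been coloured, and an acyclic set of ends of partial copies of $P$. Every other vertex waits for a neighbour in the acyclic set to be coloured, and then extends that neighbour's path. When the direction of $P$ changes, we first determine which vertices of the acyclic set will survive the whole next block. Vertices waiting for a survivor can skip that block.

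For disjoint $X,Z\subseteq V$, let $R_j(X;Z)$ be the set of ends of $j$-paths whose other vertices all lie in $X\cup Z$, with at most one of them in $Z$. The end itself may lie anywhere. Write $R_j(X)=R_j(X;\emptyset)$.

These sets increase with $X$ and $Z$, and $R_0(X;Z)=V$. For $v\notin X\cup Z$ we have the extension rule
$$v\text{ has a }d_j\text{-neighbour in }X\cap R_{j-1}(X;Z)\ \Longrightarrow\ v\in R_j(X;Z).\tag{1}$$
Indeed, the neighbour's path lies entirely in $X\cup Z$, so it avoids $v$. Theorem 1 uses only $Z=\emptyset$.

### 3.1 Crossing one block

Suppose that $d_{i+1}=\dots=d_{i+b}=d$, where $b\ge1$. Let $X,S$ be disjoint sets such that $S$ is acyclic and $S\subseteq R_i(X)$.

Put $S_0=S$. For $t=1,\dots,b$, let $K_t$ be a $d$-kernel of $S_{t-1}$ and put $S_t=S_{t-1}\setminus K_t$. Define
$$Y=X\cup K_1\cup\dots\cup K_b=(X\cup S)\setminus S_b.$$
By (1) and induction,
$$S_t\subseteq R_{i+t}(X\cup K_1\cup\dots\cup K_t)\subseteq R_{i+t}(Y)\qquad(0\le t\le b).\tag{2}$$

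**Lemma 6.** In this setting, let $Z\subseteq S_b$ and $C\subseteq V\setminus(X\cup S)$. Suppose that every vertex of $C$ has a $d$-neighbour in $S$ or belongs to $R_i(Y;Z)$. Then there are disjoint $L,B\subseteq C$ such that

(a) $\chi(L)\le b$, and $S_b\cup B$ is acyclic;

(b) $B\subseteq R_{i+b}(Y\cup L;Z)$;

(c) every vertex of $C\setminus(L\cup B)$ has a $d$-neighbour in $(S\cup L\cup B)\cap R_{i+b-1}(Y\cup L;Z)$.

*Proof.* For $t=0,\dots,b$ we construct a partition
$$C=L_1\cup\dots\cup L_t\cup B_t\cup C_t$$
in which each $L_j$ is stable. Writing $Y_t=Y\cup L_1\cup\dots\cup L_t$, we require:

(i) $B_t$ is acyclic, $B_t\subseteq R_{i+t}(Y_t;Z)$, and no vertex of $B_t$ has a $d$-neighbour in $S_b$;

(ii) every vertex of $C_t$ has a $d$-neighbour in $S_t\cup B_t$ or belongs to $R_{i+t}(Y_t;Z)$.

Start with $B_0=\emptyset$ and $C_0=C$.

Given the partition for some $t<b$, let $E$ consist of the vertices of $C_t$ with no $d$-neighbour in $S_t\cup B_t$. By (ii), $E\subseteq R_{i+t}(Y_t;Z)$. By (F1), choose an acyclic $d$-absorbing set $E'$ of the digraph induced by $E$. Put
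$$A_t=B_t\cup E',\qquad C_{t+1}=C_t\setminus E'.$$
The set $A_t$ is acyclic by (F3). None of its vertices has a $d$-neighbour in $S_b$, because $S_b\subseteq S_t$. By construction and (2),
$$\text{every vertex of }C_{t+1}\text{ has a }d\text{-neighbour in }S_t\cup A_t,\quad\text{and}\quad S_t\cup A_t\subseteq R_{i+t}(Y_t;Z).\tag{3}$$

Let $L_{t+1}$ be a $d$-kernel of $A_t$, and put $B_{t+1}=A_t\setminus L_{t+1}$. Rule (1) gives $B_{t+1}\subseteq R_{i+t+1}(Y_{t+1};Z)$, so (i) holds for $t+1$.

For (ii), take $v\in C_{t+1}$ and a neighbour $u$ supplied by (3). If $u\notin S_{t+1}\cup B_{t+1}$, then $u\in K_{t+1}\cup L_{t+1}\subseteq Y_{t+1}$. Rule (1) then gives $v\in R_{i+t+1}(Y_{t+1};Z)$. This completes the construction.

Take $L=L_1\cup\dots\cup L_b$ and $B=B_b$. Conclusions (a) and (b) follow from (i) and (F3). Conclusion (c) follows from (3) with $t=b-1$. ∎

### 3.2 Crossing all blocks

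Set $d_{m+1}=-d_m$. Call $i\in\{0,\dots,m\}$ a *breakpoint* if $i=0$ or $d_{i+1}=-d_i$.

For a breakpoint $i$, an *$i$-state* is a pair $(X,S)$ of disjoint sets such that $S$ is acyclic, $S\subseteq R_i(X)$, and, if $i>0$, every $v\notin X\cup S$ satisfies at least one of the following:

- **(α)** $v$ has a $d_{i+1}$-neighbour in $S$;
- **(β)** $v$ has a $d_i$-neighbour in $(X\cup S)\cap R_{i-1}(X)$.

In particular, $(\emptyset,\emptyset)$ is a $0$-state. Let $b_1$ be the number of arcs in the first block of $P$.

**Lemma 7.** For every breakpoint $i>0$ there is an $i$-state $(X,S)$ with $\chi(X)\le2i-b_1$.

*Proof.* Let $(X,S)$ be an $i$-state, let $i+b$ be the next breakpoint, and put $d=d_{i+1}$. We construct an $(i+b)$-state.

Define $S_b$ and $Y$ as in Section 3.1. Let $W$ be the set of vertices outside $X\cup S$ that have a $(-d)$-neighbour in $S_b$, and put $C=V\setminus(X\cup S\cup W)$.

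We check the hypothesis of Lemma 6 with $Z=\emptyset$. It is trivial if $i=0$. Otherwise, suppose that $v\in C$ has no $d$-neighbour in $S$. By (β), it has a $(-d)$-neighbour $u\in(X\cup S)\cap R_{i-1}(X)$. Since $v\notin W$, we have $u\notin S_b$, so $u\in Y$. Now (1) gives $v\in R_i(Y)$, as required.

Take $L,B$ from Lemma 6 and put
$$X'=Y\cup L,\qquad S'=S_b\cup B.$$
These sets are disjoint. By (2) and Lemma 6(a),(b), $S'$ is an acyclic subset of $R_{i+b}(X')$.

A vertex outside $X'\cup S'$ lies in $W$ or in $C\setminus(L\cup B)$. In the first case it satisfies (α) for the new state, since $d_{i+b+1}=-d$. In the second it satisfies (β), by Lemma 6(c). So $(X',S')$ is an $(i+b)$-state.

The set $X'$ is obtained from $X$ by adding at most $2b$ stable sets, and at most $b$ if $S=\emptyset$. Starting from $(\emptyset,\emptyset)$ gives the stated bound. ∎

**Proof of Theorem 1.** Let the digraph be $P$-free, where $m=k-1$. Take the $m$-state $(X,S)$ from Lemma 7. Since $R_m(X)$ is empty, so is $S$. A vertex outside $X$ would therefore satisfy (β), and would belong to $R_m(X)$ by (1). Hence $X=V$, and $\chi(V)\le2(k-1)-b_1$. ∎

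### 3.3 A rooted version

From now on, a *rooted path* is an oriented path with at least one arc, rooted at one of its endpoints.

**Lemma 8.** Let $P$ be a rooted path with $m$ arcs. Every digraph has disjoint sets $X^*,F$, with $\chi(X^*)\le2m$ and $F$ acyclic, such that the following holds. Every vertex outside $X^*\cup F$ is the root of a copy of $P$ whose other vertices lie in $X^*\cup F$, at most two of them in $F$.

*Proof.* Let $p_m$ be the root. Let $i$ be the last breakpoint before $m$, and put $b=m-i$. Take an $i$-state $(X,S)$ with $\chi(X)\le2i$, and define $S_b,Y$ as before.

Apply Lemma 6 with $Z=S_b$ and $C=V\setminus(X\cup S)$. Its hypothesis is trivial for $i=0$. For $i>0$ it holds because a vertex satisfying (β) belongs to $R_i(Y;S_b)$.

Put $X^*=Y\cup L$ and $F=S_b\cup B$. Then $\chi(X^*)\le2m$ and $F$ is acyclic. By Lemma 6(c), every $v\notin X^*\cup F$ has a $d_m$-neighbour $u\in(X^*\cup F)\cap R_{m-1}(X^*;S_b)$. Append $v$ to the path ending at $u$. The vertices of this copy that lie in $F$ are possibly $u$ and at most one other. ∎

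**Proof of Theorem 2(a).** We prove $g(T)\le\ell(k-1)-1$ by induction on $\ell$. Theorem 1 gives the case $\ell=2$.

If $\ell\ge3$, then $T$ is obtained by attaching a rooted path $P$, with $m$ arcs say, to a tree $T'$ with $\ell-1$ leaves. Apply Lemma 8 in a $T$-free digraph. The complement of $X^*\cup F$ is $T'$-free, and $\chi(F)\le k-1$ by (F5). Therefore
$$g(T)\le(\ell-1)(k-m-1)-1+2m+(k-1)\le\ell(k-1)-1.\qquad∎$$

## 4. Many paths at once

The last proof pays for one acyclic set per leaf. We now merge these sets into a few nearly acyclic sets, in which many paths can be embedded in parallel.

A digraph is *$w$-out-degenerate* if its vertices can be ordered so that each has at most $w$ earlier out-neighbours. Define *$w$-in-degenerate* symmetrically. Acyclic digraphs are $0$-out-degenerate, and both properties pass to subdigraphs.

**Lemma 9.** Let $F$ be $w$-out-degenerate or $w$-in-degenerate, and let $a,h\ge1$ be integers. There are disjoint $Y_1,\dots,Y_h\subseteq F$ such that
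$$\chi(Y_1\cup\dots\cup Y_h)\le3h(w+a)$$
and, for each $t$, every vertex of $F\setminus(Y_1\cup\dots\cup Y_t)$ has at least $a$ out-neighbours and at least $a$ in-neighbours in $Y_t$.

*Proof.* It suffices to treat $h=1$ and iterate. By symmetry, fix an order in which each vertex has at most $w$ earlier out-neighbours.

Scan the order backwards, putting a vertex in $Y^+$ if it has fewer than $a$ out-neighbours already there. Then $Y^+$ has maximum out-degree at most $w+a-1$, so $\chi(Y^+)\le2(w+a)$ by (F4).

Separately, scan forwards, putting a vertex in $Y^-$ if it has fewer than $a$ in-neighbours already there. Each vertex of $Y^-$ has at most $w+a-1$ earlier neighbours in $Y^-$, so $\chi(Y^-)\le w+a$. Take $Y_1=Y^+\cup Y^-$. ∎

Call $(Y_1,\dots,Y_h)$ an *$(a,h)$-ladder* in $F$. Embedding greedily into $Y_h,Y_{h-1},\dots$ gives the following property.

**(L)** Suppose that fewer than $a$ vertices of each $Y_t$ are forbidden. Any rooted path with at most $h$ arcs can be embedded with its root at any prescribed vertex of $F$ outside the ladder, and its other vertices at unforbidden vertices of distinct sets $Y_t$.

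Let $\mathcal P$ be a family of rooted paths, with repetitions allowed. A *base* for $\mathcal P$ in a digraph is a pair $(X,F)$ of disjoint sets with the following property. Given any subfamily of $\mathcal P$, and any prescribed roots outside $X\cup F$ (not necessarily distinct), the paths of the subfamily have copies with those roots such that:

- all non-root vertices are distinct and lie in $X\cup F$;
- each copy has at most two vertices in $F$.

**Lemma 10.** Let $r$ be a power of two. Let $\mathcal P$ consist of at most $r$ rooted paths, each having at most $H$ arcs and beginning with an arc directed away from the root. Every digraph has a base $(X,F)$ for $\mathcal P$ such that $F$ is $3r$-out-degenerate and
$$\chi(X)\le rH(2+9\log r).$$
If instead all first arcs are directed towards the roots, the same holds with $F$ being $3r$-in-degenerate.

*Proof.* The two statements are symmetric. The case $r=1$ follows from Lemma 8. To pass from $r$ to $2r$, split $\mathcal P$ into families $\mathcal P_1,\mathcal P_2$ of size at most $r$.

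Take a base $(X_1,F_1)$ for $\mathcal P_1$. Let $Y$ be the union of a $(3r,H)$-ladder in $F_1$ given by Lemma 9, so that $\chi(Y)\le18rH$. Put $F'=F_1\setminus Y$.

Partition the vertices outside $X_1\cup F_1$ into the set $W$ of those with at least $3r$ out-neighbours in $F'$, and the set $V_2$ of the rest. Take a base $(X_2,F_2)$ for $\mathcal P_2$ in the digraph induced by $V_2$. Define
$$X=X_1\cup Y\cup X_2,\qquad F=F'\cup F_2.$$
Placing the order of $F'$ before that of $F_2$ shows that $F$ is $6r$-out-degenerate. Also,
$$\chi(X)\le2rH(2+9\log r)+18rH=2rH\big(2+9\log(2r)\big).$$

Now fix a subfamily and roots outside $X\cup F$. Every root lies in $W$ or in $V_2\setminus(X_2\cup F_2)$. Embed the paths in three steps.

1. Embed the paths from $\mathcal P_1$ using $(X_1,F_1)$. Together they use at most $2r$ vertices of $F_1$.
2. Embed the paths from $\mathcal P_2$ rooted in $W$, one at a time. Go from the root to an unused out-neighbour in $F'$, and continue into the ladder by (L). Each such path uses one vertex of $F'$ and at most one from each set of the ladder. Before it is embedded, at most $2r+(r-1)<3r$ vertices of any of these sets have been used, so the embedding succeeds.
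3. Embed the remaining paths from $\mathcal P_2$ using $(X_2,F_2)$. Their non-root vertices lie in $V_2$, so they avoid those used earlier.

Each copy has at most two vertices in $F$. Hence $(X,F)$ is a base. ∎

**Lemma 11.** Let $T$ be a tree with $k\ge2$ vertices and $\ell$ leaves. There are trees $T=T_0\supset T_1\supset\dots\supset T_J$, with $|T_J|=1$, such that each $T_j$ with $j<J$ is obtained by attaching to $T_{j+1}$ a family of $r_j$ rooted paths of length at most $H_j$, where
$$\ell\ge r_0\ge\dots\ge r_{J-1},\qquad\sum_{j<J}r_jH_j\le2k,\qquad J\le1+\log_{4/3}\ell.$$

*Proof.* Stop when $T_j$ is a single vertex. If $T_j$ is a longer path, let $T_{j+1}$ be one endpoint, let $r_j=1$, and let $H_j$ be its length.

Otherwise let $r_j\ge3$ be the number of leaves of $T_j$. The *leg* of a leaf is the path from it to the nearest vertex of degree at least three. Let $H_j$ be the $\lceil r_j/2\rceil$-th smallest leg length. From each leg, of length $x$ say, delete the $\min(x,H_j)$ vertices nearest its leaf, including the leaf. Call the resulting tree $T_{j+1}$.

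At least half the legs have length at least $H_j$, so at least $r_jH_j/2$ vertices are deleted. This gives the bound on the sum.

Some number $e\ge r_j/2$ of legs lose all their arcs. Every leaf of $T_{j+1}$ is either the end of a surviving leg or a vertex that lost at least two whole legs. Thus $T_{j+1}$ has at most $r_j-e+e/2\le3r_j/4$ leaves. The other two claims follow. ∎

**Proof of Theorem 2(b).** Take the sequence from Lemma 11. Fix $s<J$, and let $D$ be $T_s$-free. We first decompose $D$, and then use the decomposition to find a $T_{s+1}$-free subdigraph.

For $j=s,\dots,J-1$ in turn, consider the paths attached to $T_{j+1}$ to form $T_j$. Apply Lemma 10 to those whose first arc leaves the root, and delete the resulting base from the current digraph. Then do the same for the other paths. In both applications use the least power of two $r\ge r_j$, so that $r<2r_j$.

After step $j$ the remaining digraph is $T_{j+1}$-free. Indeed, a copy of $T_{j+1}$ would extend through the two deleted bases to a copy of $T_j$ in the digraph present before that step. Since $T_J$ is a single vertex, nothing remains at the end.

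We have therefore partitioned $V(D)$ into a set $X$ and at most $2J$ further sets, each $6r_s$-out-degenerate or $6r_s$-in-degenerate, where
$$\chi(X)\le\sum_{j\ge s}4r_jH_j\big(2+9\log(2\ell)\big)\le8k(11+9\log\ell).$$

From each of the further sets remove an $(r_s,H_s)$-ladder. By Lemma 9, each ladder can be chosen with chromatic number at most $21r_sH_s$. Let $U$ be the union of what remains of these sets.

The digraph induced by $U$ is $T_{s+1}$-free. Otherwise, (L) would let us attach the $r_s$ missing paths one at a time, each in the ladder of the set containing its root, and obtain a copy of $T_s$. Consequently,
$$g(T_s)\le g(T_{s+1})+8k(11+9\log\ell)+42Jr_sH_s.$$
Summing over $s$ gives
$$g(T)\le8Jk(11+9\log\ell)+84Jk=O(k\log^2\ell).\qquad∎$$

## 5. Removing many leaves at once

Fan, Lu and Chen [6] proved that a digraph of maximum out-degree less than $k$ has an absorbing set of chromatic number $O(\log k)$. We need a version with multiplicity. The weights below, and the combination of Brouwer's theorem with the local lemma, are theirs. To obtain the leading constant 2, we omit each residue class of levels in turn, as in Baker's shifting technique.

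**Lemma 12.** For every $\varepsilon>0$ there is $c_\varepsilon$ with the following property. Let $k\ge2$ and $a\ge1$. Every digraph of maximum out-degree at most $k-1$ has a set $X$ such that
$$\chi(X)\le(2+\varepsilon)a+c_\varepsilon\log k$$
and every vertex outside $X$ has at least $a$ out-neighbours in $X$.

*Proof.* Choose an integer $q\ge2$ and $\eta\in(0,1)$, depending only on $\varepsilon$, such that
$$\frac{2q(1+\eta)}{(q-1)(1-\eta)}\le2+\varepsilon.$$
Put
$$\mu=\max\left\{\frac{a}{(q-1)(1-\eta)},\ \frac{3(q+4)\ln k}{\eta^2}\right\}.$$

*Levels.* Let $w_v=\sum_{t\ge0}k^{-t}n_t(v)$, where $n_t(v)$ counts the directed walks with $t$ arcs ending at $v$. The series converges by the out-degree bound, and
$$w_v=1+\frac1k\sum_{u\to v}w_u.$$
Define the *level* of $v$ to be $\lambda(v)=\lfloor\log_k w_v\rfloor$. An arc $u\to v$ satisfies $w_u<kw_v$, so $\lambda(v)\ge\lambda(u)-1$.

Fix a residue $i$ modulo $q$, and omit the levels congruent to $i$. The remaining levels form *bands* of at most $q-1$ consecutive levels. Every arc between different bands goes from the lower band to the higher one.

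Within a band, every in-degree is less than $k^q$. Indeed, each in-neighbour of $v$ in its band has weight at least $k^{\lambda(v)-q+2}$, while their total weight is less than $k^{\lambda(v)+2}$.

*Claim.* Every set $U$ avoiding the omitted levels has a subset $X_i$, of maximum out-degree at most $(1+\eta)(\mu+1)$, in which every vertex of $U\setminus X_i$ has at least $(1-\eta)\mu$ out-neighbours.

We choose $X_i$ band by band, from highest to lowest. Let $B$ be the part of $U$ in the current band. For $v\in B$, let $s_v$ be the number of its out-neighbours already chosen. For $p\in[0,1]^B$, put
$$M_v(p)=s_v+\sum_{u\in B:\ v\to u}p_u.$$
By Brouwer's theorem there is $p$ such that, for all $v\in B$,
$$p_v=\min\{1,\max\{0,\mu+1-M_v(p)\}\}.$$
Thus $p_v>0$ implies $M_v(p)<\mu+1$, and $p_v<1$ implies $M_v(p)>\mu$.

Choose each $v\in B$ independently with probability $p_v$. Let $N_v$ count all chosen out-neighbours of $v$, so that $\mathbb EN_v=M_v(p)$. The bad event for $v$ is that

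- $p_v>0$ and $N_v>(1+\eta)(\mu+1)$, or
- $p_v<1$ and $N_v<(1-\eta)\mu$.

By Chernoff's inequalities it has probability at most $2e^{-\eta^2\mu/3}\le2k^{-q-4}$. It depends on fewer than $k$ choices, and each choice affects fewer than $k^q$ bad events. Since $e\cdot2k^{-q-4}\cdot k^{q+1}\le1$, the symmetric local lemma [3] gives an outcome with no bad event.

Lower bands contain no out-neighbours of vertices of $B$, so later choices do not change these counts. This proves the claim.

*Combining the residues.* Apply the claim for $i=0,\dots,q-1$ in turn. In round $i$, let $U$ consist of the vertices not yet chosen whose level is not congruent to $i$. Put $X=\bigcup_iX_i$.

A vertex outside $X$ takes part in $q-1$ rounds, so it has at least $(q-1)(1-\eta)\mu\ge a$ out-neighbours in $X$. By (F4),
$$\chi(X)\le q\big(2(1+\eta)(\mu+1)+1\big)\le(2+\varepsilon)a+c_\varepsilon\log k$$
for a suitable $c_\varepsilon$. ∎

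**Corollary 13.** Suppose that $T$ has at most $k$ vertices and is obtained by attaching $a\ge1$ new leaves to vertices of a tree $T'$. Then
$$g(T)\le g(T')+(2+\varepsilon)a+2c_\varepsilon\log k.$$

*Proof.* Treat the in-leaves and out-leaves in two separate steps. By symmetry, it suffices to prove the bound with $c_\varepsilon$ in place of $2c_\varepsilon$ when every new leaf is an out-neighbour of its parent.

Let $D$ be $T$-free. Apply Lemma 12 to the subdigraph induced by the set $Q$ of vertices of out-degree less than $k$, obtaining $X\subseteq Q$.

Suppose that $D-X$ contains $T'$. First embed the new leaves whose parents lie in $Q$, using distinct out-neighbours in $X$. Every other parent has out-degree at least $k$, so the remaining leaves can be embedded greedily. This gives a copy of $T$, a contradiction. Hence $\chi(D)\le g(T')+\chi(X)$. ∎

**Proof of Theorem 3.** While the current tree has more than $\log k\ge2$ leaves, delete all its leaves. By Corollary 13 with $\varepsilon=1$, a round that deletes $a>\log k$ leaves decreases $g$ by at most $(3+2c_1)a$. The total decrease is $O(k)$.

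The final tree is a single vertex or has at most $\log k$ leaves. By Theorem 2(b), its value of $g$ is $O(k(\log\log k)^2)$. ∎

**Proof of Theorem 4.** Root $T$ at a centre. Delete the vertices at distances $h,h-1,\dots,1$ in turn, applying Corollary 13 each time. This gives $g(T)\le(2+\varepsilon)(k-1)+2c_\varepsilon h\log k$. ∎

## 6. The fractional chromatic number

The fractional chromatic number $\chi_f$ is the least total weight of a nonnegative weighting of the stable sets that covers every vertex with weight at least one. Write $N^d(v)$ for the set of $d$-neighbours of $v$, and $N^d[v]=N^d(v)\cup\{v\}$.

The next lemma is a form of the fractional domination argument of Harutyunyan, Le, Newman and Thomassé [8]. Our use of it is in the spirit of the median-order embeddings of Havet and Thomassé [9].

**Lemma 14.** For each $d\in\{+,-\}$, every nonempty digraph has a random stable set $I$ with $\mathbb E|I\cap N^d[v]|>1/2$ for every vertex $v$.

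*Proof.* Take $d=+$. By the minimax theorem, it suffices to show that for every probability distribution $w$ on the vertices there is a stable set $I$ with
$$\sum_v w(v)\,|I\cap N^+[v]|=\sum_{u\in I}w(N^-[u])>\tfrac12.$$

Start with the support of $w$. In any digraph,
$$\sum_uw(u)\big(w(N^-(u))-w(N^+(u))\big)=0.$$
So the current digraph has a vertex $u$ with $w(N^-(u))\ge w(N^+(u))$. Put $u$ in $I$, and delete $u$ and all its neighbours. More than half of the deleted weight lies in $N^-[u]$. Repeat until nothing remains. ∎

**Proof of Theorem 5.** Averaging the two distributions in Lemma 14 gives, in any nonempty digraph, a random stable set with
$$\mathbb E|I\cap N^d[v]|>\tfrac14\qquad\text{for all }v\text{ and both }d.\tag{4}$$

Give every vertex of $D$ mass one. In phase $i$, let $A_i$ be the set of vertices with positive mass, and choose a random stable set $I_i$ satisfying (4) in the digraph induced by $A_i$. Decrease the mass of each $v\in A_i$ at rate $\Pr(v\in I_i)$ until some mass reaches zero. Let $\tau_i$ be the duration of the phase.

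After finitely many phases, with $A_1\supset\dots\supset A_n\ne\emptyset$, all mass is gone. The distributions of the $I_i$, weighted by the $\tau_i$, form a fractional colouring. Hence $\chi_f(D)\le\sum_i\tau_i$.

Suppose that $D$ is $T$-free. Order the vertices of $T$ so that each after the first has exactly one earlier neighbour, and embed the first in $A_n$. For $i=n,n-1,\dots,1$, extend the embedding in this order for as long as possible inside $A_i$. Let $U$ be the final set of used vertices, so that $|U|\le k-1$.

When the extension stops in $A_i$, there are an embedded vertex $v\in A_i$ and a direction $d$ such that all of $N^d[v]\cap A_i$ is used. By (4), the set $U$ loses mass more than $\tau_i/4$ during phase $i$. Therefore
$$k-1\ge|U|>\tfrac14\sum_i\tau_i\ge\tfrac14\chi_f(D).$$

For an arborescence, start the order at its root. Only one direction $d$ occurs, so Lemma 14 can be used without averaging. This replaces $1/4$ by $1/2$. ∎

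## References

[1] L. Addario-Berry, F. Havet, C. Linhares Sales, B. Reed and S. Thomassé, Oriented trees in digraphs, *Discrete Math.* 313 (2013), 967–974.

[2] L. Addario-Berry, F. Havet and S. Thomassé, Paths with two blocks in $n$-chromatic digraphs, *J. Combin. Theory Ser. B* 97 (2007), 620–626.

[3] N. Alon and J. Spencer, *The Probabilistic Method*, Wiley.

[4] S. Bessy, D. Gonçalves and A. Reinald, Oriented trees in $O(k\sqrt k)$-chromatic digraphs, a subquadratic bound for Burr's conjecture, arXiv:2402.19351.

[5] S. A. Burr, Subtrees of directed graphs and hypergraphs, *Congr. Numer.* 28 (1980), 227–239.

[6] L. Fan, J. Lu and Y. Chen, A near-linear upper bound for Burr's conjecture, arXiv:2609.18175.

[7] J. Fox, M. Kwan and B. Sudakov, Acyclic subgraphs of tournaments with high chromatic number, arXiv:1912.07722.

[8] A. Harutyunyan, T.-N. Le, A. Newman and S. Thomassé, Domination and fractional domination in digraphs, *Electron. J. Combin.* 25 (2018).

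[9] F. Havet and S. Thomassé, Median orders of tournaments: a tool for the second neighborhood problem and Sumner's conjecture, *J. Graph Theory* 35 (2000), 244–256.

[10] D. Kühn, R. Mycroft and D. Osthus, A proof of Sumner's universal tournament conjecture for large tournaments, *Proc. London Math. Soc.* 102 (2011), 731–766.

[11] S. Nassar and R. Yuster, Acyclic subgraphs with high chromatic number, arXiv:1811.05734.

[12] S. Nassar and R. Yuster, All feedback arc sets of a random Turán tournament have $\lfloor n/k\rfloor-k+1$ disjoint $k$-cliques (and this is tight), arXiv preprint, 2021.

[13] A. Rényi and G. Szekeres, On the height of trees, *J. Austral. Math. Soc.* 7 (1967), 497–507.

[14] O. Riordan and A. Scott, A short proof of the Erdős–Sós conjecture, arXiv:2609.15893.

[15] G. Santos, M. Stein and E. Williams, Are trees really just butterflies in disguise?, arXiv:2609.09142.
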